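\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\ff}{\mathbf f}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Op}{Op}

\title{Eigenfunctions for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper gives lower bounds for the mass of eigenfunctions on small open subsets of a Sinai billiard, $S=\mathbb T^2\setminus\mathcal O$. Here $\mathbb T^2=\R^2/\mathbb Z^2$, and $\mathcal O\ne\emptyset$ is a finite union of open convex obstacles with smooth boundaries of positive curvature, whose lifts to the plane have disjoint closures. We write $S^\circ$ for the interior of $S$ and $\Delta$ for the Dirichlet or Neumann Laplacian.

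Burq and Zworski \cite[Theorem 2]{BZ} (see also Marzuola \cite{Ma}) proved that
\begin{equation}\label{eq:main}
-\Delta u=\lambda u\ \Longrightarrow\ \int_V|u|^2\,dx\ge\frac1{C(V)}\int_S|u|^2\,dx
\end{equation}
when $V$ is a neighbourhood of the whole of $\partial\mathcal O$. The later results for polygons and polyhedra \cite{HHM},\cite{CGM},\cite{QD} also observe near every point where diffraction can occur. On closed negatively curved surfaces any non-empty open set will do, as shown by Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN}. Vacossin \cite{Va} adapted their method to scattering by convex obstacles, under a no-eclipse condition which keeps trapped rays away from glancing. In a Sinai billiard, glancing rays are dense.

A \emph{corridor} is a maximal open strip of parallel closed geodesics of $\mathbb T^2$ avoiding $\overline{\mathcal O}$. There are finitely many corridors, and each is bounded by two closed geodesics, its \emph{edges}. We prove \eqref{eq:main} for \emph{every non-empty open set $V$ which meets the edges} (Theorem \ref{t:2}). Thus a neighbourhood of finitely many points always suffices, and every non-empty open set suffices if the horizon is finite. The reason is a dichotomy (Theorem \ref{t:1}): a semiclassical measure either has full support or lives on the geodesics running along the closed corridors. No genericity is assumed, and closed glancing orbits are allowed.

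From \cite{DJ},\cite{DJN} we take the idea that a hole in the support creates gaps in the stable and unstable directions. From Bourgain--Dyatlov \cite{BD} we take the idea that quasi-analyticity forbids such gaps. We avoid quantum propagation for logarithmic times. Instead we show that the Husimi measure is invariant up to $\sqrt h$ in a transport distance (for smooth Hamiltonians, compare Cotler--Hern\'andez \cite{CH}). This produces a stationary random pseudo-orbit, and all long-time arguments become classical. Blowing up at scale $\sqrt h$ around a typical point then gives a non-zero distribution which contradicts Beurling's gap theorem.

\section{Preliminaries}

Put $P=-h^2\Delta-1$. The parameter $h$ runs through a sequence with $\sum h^{1/20}<\infty$. Limits, the symbols $O,o,\gg$, and the words ``for small $h$'' refer to a fixed free ultrafilter, so that bounded sequences converge.

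We first recall two estimates. For the first see \cite{BZ2},\cite{BZ3}. The second is the non-trapping bound \cite{MS},\cite{Vai}.

\begin{prop}\label{p:old}
(a) If $J\subset(0,w)$ is open and non-empty, then uniformly in $z\in\R$ and $v\in H^1_0(0,w)$,
\[ \|v\|_{L^2}\le C\big(\|v''+zv\|_{H^{-1}}+\|v\|_{L^2(J)}\big).\]
(b) Let $O\subset\R^2$ be one lifted obstacle, or empty, and let $R_O$ be the outgoing inverse of $P$ outside $O$, with our boundary condition. Then $\|\chi R_O\chi\|\le C/h$ for $\chi\in C_c^\infty(\R^2)$.
\end{prop}

Let $\ell\neq0$ be a linear form on $T^*\R$. An open interval $I$ is an \emph{$\ell$-gap} of $\ff\in\mathcal S'(\R)$ if $\psi(\ell)^w\ff=0$ for all $\psi\in C_c^\infty(I)$, in the Weyl quantization with $h=1$.

\begin{prop}\label{p:beur}
Let $\ell_1,\ell_2$ be independent. If $\ff$ has an $\ell_1$-gap, and has $\ell_2$-gaps $I_j$ with $|I_j|\to\infty$ and $\operatorname{dist}(0,I_j)\le C|I_j|$, then $\ff=0$.
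\end{prop}

\begin{proof}
By metaplectic invariance we may take $\ell_1=\xi$, $\ell_2=x$. Beurling's theorem \cite[\S VII.A]{Ko} says that an $L^1$ function is zero if its Fourier transform vanishes on an interval and the function vanishes on disjoint intervals $(a_j,b_j)\subset(1,\infty)$ with $\sum(b_j-a_j)^2/a_j^2=\infty$. Apply it to $\psi_1\cdot(\psi_2*\ff)$, or its reflection, where $\widehat\psi_1,\psi_2\in C_c^\infty$ are supported near $0$.
\end{proof}

We need the following facts about the collision map, valid with finite or infinite horizon \cite[Chapters 4--6]{CM}. The map is ergodic. In the usual coordinates, its local stable manifolds are decreasing curves with slopes in a compact subset of $(-\infty,0)$, and their holonomy is absolutely continuous. Finally, Sinai's fundamental theorem holds: if $x$ has no future tangency and $A>0$, then on any short enough unstable segment $W$ through $x$, at least half of the points have stable manifolds extending a distance $A|W|$ on both sides.

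\begin{prop}\label{p:dense}
Every increasing arc in the collision space contains uncountably many points with dense forward orbits.
\end{prop}

\begin{proof}
The points with a future tangency lie on countably many strictly decreasing curves, so some interior point $x$ of the arc has none. For $A$ large and $W$ short, the stable manifolds above cross the arc. By absolute continuity their union has positive area. Hence uncountably many of them contain a point with dense forward orbit, and then all their points have this property.
\end{proof}

We finish with the calculus on $T^*\mathbb S^1$, in coordinates $\rho=(p,\varphi)$ with $p^w=-hD_\varphi$; see \cite[Chapters 4, 11, 13]{Zw}. We write $a\in S_{1/2}$ if $|\partial^\alpha a|\le C_\alpha h^{-|\alpha|/2}$; then $a^w$ is bounded. We call $a$ \emph{slowly varying} if also $\partial^\alpha a=o(h^{-|\alpha|/2})$ for $\alpha\ne0$. In that case $\|a^w\|\le\sup|a|+o(1)$, and $a^wb^w$ and $b^wa^w$ equal $(ab)^w+o(1)$ for $b\in S_{1/2}$.

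Regard $f\in L^2(\mathbb S^1)$ as a periodic function. Let $U_\rho$ be the translation and dilation with $U_\rho a^w=a(\rho+\sqrt h\,\cdot)^wU_\rho$, where the right side is quantized with $h=1$. Let $g_\zeta$, $\zeta\in\R^2$, be the standard coherent states. The Husimi measure of $f$ and the anti-Wick quantization are
\[ d\mu_h=(2\pi h)^{-1}|\langle U_\rho f,g_0\rangle|^2d\rho,\qquad \Op^+(\beta)=\big(\beta*(\pi h)^{-1}e^{-|\cdot|^2/h}\big)^w .\]
They satisfy $\langle\Op^+(\beta)f,f\rangle=\int\beta\,d\mu_h$ and $\|\Op^+(\beta)f\|^2\le\int|\beta|^2d\mu_h$. The difference $\Op^+(a)-a^w$ is $o(1)$ if $a$ is slowly varying, and $O(\sqrt h)$ if $\nabla a\in S_{1/2}$. If $f$ is bounded in $L^2$, $a\in S_{1/2}$, and for each $R$ the $R\sqrt h$-neighbourhood of $\supp a$ has $\mu_h$-measure $o(1)$, then $\|a^wf\|\to0$.

If $\mathcal U$ is a Fourier integral operator with principal symbol of modulus one, quantizing a local symplectomorphism $\Phi$, then for $a\in S_{1/2}$ with small support (compare \cite{NSZ})
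\begin{equation}\label{eq:eg}
\mathcal U^*a^w\mathcal U=(a\circ\Phi)^w+O(h^{1/2}),
\end{equation}
uniformly in compact families. Indeed, $\mathcal U$ is microlocally a pseudodifferential operator, which commutes with $a^w$ up to $O(h^{1/2})$, times the evolution generated by some $q_t^w$. In the Weyl calculus $\frac ih[q_t^w,a^w]=\{q_t,a\}^w+O(h^2h^{-3/2})$.

\section{The return map}\label{s:cl}

Let $d_0$ be the least distance between lifted obstacles. Fix finitely many transparent discs $B_i=B(z_i,\tau_i)$, $\tau_i<d_0/100$, with disjoint closures in $S^\circ$, such that every piece of trajectory of length $d_0/100$ enters one of them. To find them, take the discs of radius $0.4$ at $\mathbb Z^2$ and of radius $0.2$ at $\mathbb Z^2+(\frac12,\frac12)$, which block all long segments. Shrink this array by a large integer and discard the discs very near $\mathcal O$. Small changes of the radii are allowed.

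Put $\omega=(\cos\varphi,\sin\varphi)$ and $\omega^\perp=\partial_\varphi\omega$. Let $\Sigma$ be the disjoint union of the annuli $\{(p,\varphi):|p|<\tau_i\}$, where $(p,\varphi)$ represents the point $z_i+p\omega^\perp$ with velocity $\omega$. We use the sup norm on $\Sigma$, lifting $\varphi$ to $\R$ when needed.

The return map $F$ is smooth on the open set $\RR_1$ of points which return before any tangency with an obstacle or a disc. This set has finitely many \emph{branches}, labelled by the two discs and the reflecting obstacle, if there is one. Accordingly a branch is \emph{free} or \emph{reflecting}. Up to sign, $dF$ is a product of the maps
\begin{equation}\label{eq:jac}
(y,\eta)\mapsto(y+t\eta,\eta),\qquad (y,\eta)\mapsto(y,\eta+ky),\quad k=2\kappa/\sin\theta ,
\end{equation}
acting on $(y,\eta)=(dp,d\varphi)$. Here $t\asymp1$ is a flight length, $\kappa$ is the curvature, and $\theta$ is the angle between the ray and the boundary. So $F$ preserves increasing curves, and $\Sigma\setminus\RR_1$ is contained in finitely many strictly decreasing arcs. For a step nearly tangent to an obstacle, let $Z=\pm(p-H(\varphi))$ be the signed distance from its line to the parallel tangent, positive when the line misses. Then $dZ=\pm(dp+t\,d\varphi)$ with $t\asymp1$, and $-Z\asymp\sin^2\theta$ on reflecting lines.

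Let $\Sigma_*$ be the image of the reflecting branches. Put $\lambda(\rho)=1+c/\sin\theta$ on $\Sigma_*$, where $\theta$ belongs to the reflection just undergone and $c$ is small. Put $\lambda(\rho)=1$ elsewhere, and $\lambda_0=1+c$. Fix an open rectangle $\VV\subset\Sigma$ and define, for $n\ge0$,
\begin{gather*}
\RR_0=\Sigma,\quad \RR_{n+1}=\RR_1\cap F^{-1}\RR_n,\quad \VV_n=\RR_n\cap F^{-n}\VV,\\
r_n(\rho)=\operatorname{dist}(\rho,\RR_n^c),\qquad v_n(\rho)=\operatorname{dist}(\rho,\VV_n^c),
\end{gather*}
with complements taken in $\R\times\mathbb S^1$. Everything below has a time-reversed version, with $\RR_{-n}=F^n\RR_n$ and $r_{-n}$, in which increasing and decreasing curves are exchanged.

\begin{prop}\label{p:rect}
If an increasing arc lies in $\RR_n$, or in $\VV_n$, then so does the rectangle spanned by its endpoints. For $d=r$ or $d=v$, and $n\geq1$,
\begin{equation}\label{eq:exp}
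d_{n-1}(F\rho)\ge\lambda(F\rho)\,d_n(\rho).
\end{equation}
\end{prop}

\begin{proof}
The set $\Sigma\setminus\RR_1$ is closed, and the first tangency of any of its points persists along a decreasing curve through that point. So each of its points lies on a decreasing curve in $\Sigma\setminus\RR_1$ crossing the whole annulus. If such a curve meets the rectangle, it meets the arc. Thus the rectangle lies in $\RR_1$. By \eqref{eq:jac} it is mapped into the rectangle spanned by the image of the arc, and induction gives the first claim.

For \eqref{eq:exp}, apply this to the image of the segment $\rho+x(1,1)$, $|x|<d_n(\rho)$. Both components of $\pm dF(1,1)$ are at least $\lambda(F\rho)$ along it. In the reflecting case this uses $r_1(\rho)\le C\sin^2\theta(\rho)$, which gives $\sin\theta\le C\sin\theta(\rho)$ on the segment.
\end{proof}

The next proof uses the cross-ratio method of one-dimensional dynamics.

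\begin{prop}\label{p:schw}
For $n\ge1$, $|dF^n(\rho)(1,1)|\le C/r_n(\rho)$. In particular $r_n\le C/n$.
\end{prop}

\begin{proof}
Follow the segment $\rho+x(1,1)$, $|x|\le r<r_n(\rho)$, through its $N$ reflections. Let $s_j$ be the $j$-th collision point and $t_j$ the flight after it. Let $\eta_j>0$ be the angular derivative after this collision, with $\eta_0=1$, and let $\varrho_j=y_j/\eta_{j-1}\ge c$. By \eqref{eq:jac},
\begin{gather*}
\eta_j=(1+k_j\varrho_j)\eta_{j-1},\qquad \varrho_1=1+t_0,\qquad \varrho_{j+1}=t_j+\frac{\varrho_j}{1+k_j\varrho_j},\\
|\theta_j'|=\tfrac12(\eta_{j-1}+\eta_j),\qquad |(\cos\theta_{j+1})'|=\eta_j(\sin\theta_{j+1}+\kappa_{j+1}\varrho_{j+1}).
\end{gather*}
The numbers $\epsilon_j=\int\eta_j\,dx$ grow geometrically and $\epsilon_N\le\pi$, so $\sum\epsilon_j\le C$. Also $\osc s_j+\osc\theta_j\le C\epsilon_j$. The recursion for $\varrho_j$ is a uniform contraction which is Lipschitz in $s_j,s_{j+1},\theta_j$. Hence $\sum\osc\varrho_j\le C$, and therefore
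\[ \sum_j\osc\log\big(|(\cos\theta_{j+1})'|/|\theta_j'|\big)\le C .\]
For a positive function $w$ put $\Lambda(w)=w(0)\big(1/\int_{-r}^0w+1/\int_0^rw\big)$. Then $\Lambda(gw)\le e^{\osc\log g}\Lambda(w)$. The cosine has negative Schwarzian derivative on $(0,\pi)$, so it expands cross-ratios \cite[\S IV.1]{MvS}. That is, $\Lambda(|\theta_j'|)\le\Lambda(|(\cos\theta_j)'|)$. Since $\Lambda(|(\cos\theta_1)'|)\le C/r$, we get $\Lambda(|\theta_N'|)\le C/r$.

At the final section $y=\varrho_{N+1}\eta_N$, where $\varrho_{N+1}\ge c$ has bounded oscillation and $\eta_N\asymp|\theta_N'|$ (or $\eta_N=1$ if $N=0$). So $\Lambda(y)\le C/r$. As $\int y\,dx\le C$ and $\eta_N\le Cy$, the first claim follows. The second follows from $y\ge cn$.
\end{proof}

Let $X(a,b)=\{\rho\in\Sigma: r_n(\rho)\notin[a,b]\text{ for all }n\ge0\}$, and let $X^-(a,b)$ be its time-reversed version.

\begin{prop}\label{p:sparse}
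Let $8a\le b\le1$. In any square of side $b/4$, the set $X(a,b)$ lies within distance $a$ of at most $C$ decreasing curves.
\end{prop}

\begin{proof}
Take $\rho\in X(a,b)$ in the square, and the first $n$ with $r_n(\rho)<a$. Then $r_n<b$ on the square, so $r_n<a$ on its intersection with $X(a,b)$. If $n=0$, use $\partial\Sigma$. Otherwise $F^{n-1}$ is smooth and monotone on the square $Q$ of half-side $b$ about $\rho$, and $\varphi$ varies by at most $2\pi$ on the image. So $Q\setminus\RR_n$ is covered by the preimages of boundedly many decreasing arcs. Each preimage lies on a decreasing curve.
\end{proof}

\begin{prop}\label{p:hole}
Let $\rho=\rho(h)$ satisfy $r_1(\rho)\ge\sqrt h$, and let $n=n(h)$ be the last index with $r_n(\rho)\ge\sqrt h$. There is an interval $I\subset[-\frac12,\frac12]$ of positive length, independent of $h$, such that $W=\rho+\sqrt h\,I\cdot(1,1)$ has one of these properties:
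\begin{enumerate}
\item for some $m\ge1$, $W\subset\VV_{n+m}$ for small $h$;
\item for every $m$, $W\subset\RR_{n+m}$ for small $h$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{p:schw} the curves $\gamma_h(x)=F^n(\rho+\sqrt h(x,x))$, $|x|\le\frac12$, are uniformly Lipschitz. Let $\gamma$ be their limit.

Suppose that $\gamma$ is not constant. Its image is an increasing Lipschitz graph over an interval of $p$'s, so all but countably many of its points lie in $\bigcap_m\RR_m$. If one of these points has a future reflection, Proposition \ref{p:dense} gives $x$ and $m\geq 1$ with $\gamma(x)\in\VV_m$. As $\VV_m$ is open, (1) follows. Otherwise all of them have rational directions, so the image consists of parallel closed geodesics. A subarc then lies in $\bigcap_m\RR_m$, and (2) follows.

Suppose now that $\gamma\equiv q$. We adapt Bunimovich's argument for linear complexity \cite{BSC}. Let $t_1<t_2<\cdots$ be the positive times at which the trajectory of $q$ is tangent to an obstacle or a disc. The billiard flow is continuous, so in bounded time nearby trajectories can have tangencies only near these. Call $x$ a \emph{cut of order $j$} if the first tangency of $\gamma_h(x)$ is near $t_j$. The cuts of order at most $j$ divide $[-\frac12,\frac12]$ into pieces with distinct patterns of hits and misses at $t_1,\dots,t_j$. This follows by induction, since each piece gives an increasing curve, which crosses the next tangency curve at most once.

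We claim that at most two of these pieces contain cuts of higher order. Use coordinates $(y,\eta)$ centred on the trajectory of $q$ at a time between $t_j$ and $t_{j+1}$. After time $t_i$, $i\le j$, each half of the $i$-th tangency curve is a strictly increasing curve ending at $q$. It meets the later tangency curves, which are decreasing and pass through $q$, only at $q$. So it stays increasing. Near $q$, the two quadrants $y\eta<0$ therefore contain no trajectory with an earlier tangency, and each has a single pattern. By time reversal they contain all nearby trajectories, other than that of $q$, with a later tangency. This proves the claim.

If the limits of cuts take at most one value in $(-\frac12,\frac12)$, then (2) is clear. Otherwise for some $j$ there are three pieces of positive limiting length, and one of them is never cut again.
\end{proof}

\section{Propagation}\label{s:q}

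In this section and the next, $u=u(h)$ lies in the domain of $\Delta$ and
\begin{equation}\label{eq:qm}
\|u\|=1,\qquad \|Pu\|=o\big(h/\log(1/h)\big).
\end{equation}
Put $\varepsilon_h=\max(h^{-1}\|Pu\|,h^{1/20})$. Let $\mu$ be the semiclassical measure of $u$ on $S^*S^\circ$. It is invariant along segments in $S^\circ$, and it gives the limit of $|u|^2dx$ on $S^\circ$ \cite[Chapter 5]{Zw}.

A ball of radius $d_0/3$ meets at most one obstacle. By Proposition \ref{p:old}(b), on such a ball $u$ differs by $O(\varepsilon_h)$ in $L^2$ from an exact solution satisfying the boundary condition.

We represent solutions by plane waves, as in the scattering approach of \cite{SS}:
\[ E_z\psi(x)=(2\pi h)^{-1/2}\int e^{i(x-z)\cdot\omega/h}\psi(\varphi)\,d\varphi .\]
Take $\tau_i''>\tau_i'$ slightly larger than $\tau_i$. The functions $E_{z_i}e^{im\varphi}$ are orthogonal on $B(z_i,\tau_i'')$. By Bessel asymptotics their norms are $\asymp1$ for $|hm|\le\tau_i'$. Let $E_{z_i}f_i$ be the projection of $u$ on the span of these last functions. Then $u\mapsto f_i$ is bounded, and exact solutions satisfy $u=E_{z_i}f_i+O(h^\infty)$ near $\overline B_i$. Write $f=(f_i)$, and let $\mu_h$ be its Husimi measure. Stationary phase gives
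\begin{equation}\label{eq:flux}
\mu=(\lim\mu_h)\otimes dt\quad\text{near }\overline B_i .
\end{equation}

On a reflecting branch we use the incoming and outgoing directions $(\varphi_-,\varphi_+)$ as coordinates. The initial and final values $p_\mp$ of $p$ are smooth functions of them, and
\begin{equation}\label{eq:twist}
|\partial p_\mp/\partial\varphi_\pm|=\sin\theta/2\kappa .
\end{equation}
Give $\RR_1$ the length element $\sin\theta\,|d(\varphi_-,\varphi_+)|$ on reflecting branches and $|d(p,\varphi)|$ on free ones. Up to a constant it is dominated by the Euclidean length at either end of the step. Let $D(\rho)$ be the resulting distance to the boundary of the branch. On reflecting branches $D\le C\sin^2\theta$. For a function $b$ on $\RR_1$ put $b_+=b\circ F^{-1}$, and extend both by zero.

\begin{prop}\label{p:q}
(a) Let $b$ be compactly supported in one branch. If the branch is free, assume that $b\in S_{1/2}$ and that $r_1\gg\sqrt h$ on $\supp b$. If it is reflecting, assume that $\sin\theta\ge ch^{1/4}$ on $\supp b$ and that
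\begin{equation}\label{eq:class}
|\partial^\alpha_{\varphi_-,\varphi_+}b|\le C_\alpha(\sin\theta/\sqrt h)^{|\alpha|}.
\end{equation}
Then $b,b_+\in S_{1/2}$, and
\[\langle b^wf,f\rangle-\langle b_+^wf,f\rangle\to0,\qquad \|b^wf\|-\|b_+^wf\|\to0.\]
(b) If $b$ is $1$-Lipschitz for the above length and $|b|\le D$, then
\[ \Big|\int(b-b_+)\,d\mu_h\Big|\le C\big(\sqrt h+\varepsilon_h\sup|b|\big).\]
\end{prop}

\begin{proof}
We work on one branch and replace $u$ by an exact solution. This changes $f$ by $O(\varepsilon_h)$, which the stated errors allow. For (b), replace $b$ by $\operatorname{sgn}b\,\max(|b|-\sqrt h,0)$ and mollify at scale $c\sqrt h$ in the above length. This changes $b$ by $O(\sqrt h)$. Afterwards $D\ge\sqrt h/2$ on $\supp b$ and $\nabla b,\nabla b_+\in S_{1/2}$. It then suffices to compare the Weyl quantizations with error $O(\sqrt h)$.

Let $v=E_{z_i}\psi$, with $\psi$ microlocalized near a line meeting $\overline B_i$. By Plancherel's formula, the flux $\frac h{2i}\int(\bar v\,\partial_nu-u\,\partial_n\bar v)$ through a cross-section of the beam at $B_i$ equals $\langle f_i,\psi\rangle+O(h^\infty)$. By Green's formula the total flux out of any region is zero. The Cauchy data of $u$ are polynomially bounded, so curves on which $v=O(h^\infty)$ can be ignored.

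\emph{Free branches.} Changing the centre $z$ to $z'$ multiplies $f_i$ by $e^{i(z'-z)\cdot\omega/h}$, and \eqref{eq:eg} applies. Let $f_\mp$ be the data at the two ends, referred to a common centre. Near a segment which does not touch an obstacle, Green's formula gives $f_-=f_+$ microlocally.

Near a tangent segment we may assume that $Z=p-H(\varphi)$, where $H=\max_{x\in\overline O}(x-z)\cdot\omega^\perp$. Take
\[\psi=\chi(\varphi)\exp\Big(-\frac ih\int^\varphi(H+\zeta)\Big),\qquad c\sqrt h\le\zeta\le c .\]
For $x\in\overline O$, the derivative $\phi'$ of the phase in $E_z\psi(x)$ satisfies $|\phi'|\ge\zeta$. Since it has a sign for all $\varphi$, also $|\phi''|\le C|\phi'|^{1/2}$. Each integration by parts gains $h\zeta^{-3/2}\le Ch^{1/4}$, so $E_z\psi=O(h^\infty)$ on $\overline O$. Hence $\langle f_+-f_-,\psi\rangle=O(h^\infty)$.

Conjugate by $e^{i\int H/h}$, so that $Z$ becomes the frequency variable. We have shown that $f_+$ and $f_-$ agree locally at frequencies $Z\ge c\sqrt h$. Compose $b^w$ with a smooth cutoff to $Z\le 2c\sqrt h$. For small $c$ the supports are disjoint, so the product has norm $o(1)$ in case (a), and $O(\sqrt h)$ in case (b), where $\nabla b\in S_{1/2}$. This settles the free case.

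\emph{Reflecting branches.} Cover $\{\sin\theta\ge ch^{1/4}\}$ by boxes $Q$ in $(\varphi_-,\varphi_+)$ with bounded overlap. Their sides are a small multiple of $\vartheta$, the value of $\sin\theta$ at the centre. Write $b=\sum b_Q$ using a partition of unity. Fix $Q$, move the origin to its central collision point, and let $f_\mp$ be the recentred data. Parametrize the boundary $x(s)$ by the angle $s$ of its tangent, with $x(0)=0$, oriented so that $\theta\le\pi/2$ at the centre. Put
\[ s=\vartheta\tilde s,\qquad\varphi=\vartheta\tilde\varphi,\qquad p=\vartheta^2\tilde p,\qquad\hbar=h/\vartheta^3\le Ch^{1/4}.\]
Then
\[ x(s)\cdot\omega=\int_0^s\frac{ds'}{\kappa(s')}-\vartheta^3\Psi(\tilde s,\tilde\varphi),\qquad
\Psi=\int_0^{\tilde s}\frac{1-\cos\vartheta(t-\tilde\varphi)}{\vartheta^2\kappa(\vartheta t)}\,dt .\]
The function $\Psi$ is smooth uniformly down to $\vartheta=0$. On the incoming and outgoing lines of $Q$ we have $|\partial_{\tilde s}\partial_{\tilde\varphi}\Psi|=\sin\theta/\vartheta\kappa\asymp1$.

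For $\psi$ which is $\hbar$-microlocalized near the incoming or outgoing lines, let $K_\mp\psi$ be the trace of $E_0\psi$ on the arc of collision points. In the Neumann case take the normal derivative instead. Up to a common factor, $K_\mp$ are elliptic $\hbar$-Fourier integral operators with phase $-\Psi$. Their principal symbols have equal moduli at lines related by reflection. So $K_-^{-1}K_+$ quantizes the inverse reflection, with principal symbol of modulus one, and these operators form a compact family.

Apply Green's formula in the two tubes swept out, between the discs and the arc, by the lines of an enlarged box. On their sides the beams are $O(\hbar^\infty)=O(h^\infty)$, by non-stationary phase. By the boundary condition, the integral over the arc involves only $K_\mp\psi$. Hence
\[ \langle f_+,\psi\rangle=\pm\langle f_-,K_-^{-1}K_+\psi\rangle+O(h^\infty),\]
that is, $f_+=\pm(K_-^{-1}K_+)^*f_-$ microlocally on a fixed dilate of $Q$.

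Since $\vartheta^2/\sqrt h\le\hbar^{-1/2}$, condition \eqref{eq:class} puts $b_Q$ in the class $S_{1/2}$ for the parameter $\hbar$. Undoing the scaling also gives $b,b_+\in S_{1/2}$. The recentring phase $\vartheta^{-3}z_i\cdot\omega(\vartheta\tilde\varphi)$ is a quadratic polynomial, for which the Weyl calculus is exactly covariant, plus a uniformly smooth function. So \eqref{eq:eg} gives
\[ |\langle b_Q^wf,f\rangle-\langle (b_Q)_+^wf,f\rangle|\le C\hbar^{1/2}\|\chi_Q^wf\|^2+O(h^\infty),\]
where $\chi_Q$ is a cutoff to the dilated box. For every choice of signs $\sum\pm\chi_Q$ is bounded in $S_{1/2}$, so $\sum\|\chi_Q^wf\|^2\le C$. This proves the first limit in (a). The second follows in the same way from the terms $\langle b_Q^wf,b_{Q'}^wf\rangle$, which are negligible unless the boxes are neighbours. In case (b), $\vartheta^{-2}b_Q$ satisfies \eqref{eq:class}, and $\vartheta^2\hbar^{1/2}\le\sqrt h$.
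\end{proof}

We now fix the radii. Let $\mathcal A_h\subset\Sigma$ consist of the points whose trajectory, for $|t|\le d_0$, uses a line within $h^{1/10}$ of being tangent to a nearby circle $\partial B_i$. For a given point, this happens for a set of radii of measure $O(h^{1/10})$. By Fubini's theorem and the Borel--Cantelli lemma, we can choose the radii so that $\mu_h(\mathcal A_h)\le h^{1/20}$ for small $h$. If $\rho$ or $F\rho$ lies outside $\mathcal A_h$, then
\begin{equation}\label{eq:comp}
D(\rho)\asymp r_1(\rho)\asymp r_{-1}(F\rho)\asymp|Z(\rho)|\quad\text{once one of them is }O(h^{9/20}).
\end{equation}
Indeed, a path of length $l=O(h^{9/20})$ starting where $|Z|\ge Cl$ moves the lines by $O(\sqrt l)=o(h^{1/10})$, so it cannot leave the branch.

\begin{prop}\label{p:chain}
There is a finite shift-invariant measure $\mathbb P_h$ on sequences $(\rho_j,e_j)\in\Sigma\times[0,\infty]$, $j\in\mathbb Z$, under which $\rho_0$ has law $\mu_h|_\Sigma$ and
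\[ \mathbb P_h(e_0=\infty)\le C\varepsilon_h,\qquad \mathbb E_h(e_0;\,e_0<\infty)\le C\sqrt h .\]
If $e_0<\infty$, then $\rho_0,\rho_1\notin\mathcal A_h$, $|D(\rho_0)-D(F^{-1}\rho_1)|\le e_0$, and one of the following holds:
\begin{enumerate}
\item $r_1(\rho_0)\le e_0$ and $r_{-1}(\rho_1)\le e_0$;
\item there is $\rho'$ with $|\rho'-\rho_0|,|F\rho'-\rho_1|\le e_0$, and $\rho_0,\rho',F^{-1}\rho_1$ lie in one branch, with comparable values of $\sin\theta$ if it is reflecting.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbf d$ be the path distance on $\RR_1$ with all branch boundaries collapsed to one point. The measures $\mu_h|_\Sigma$ and $F^{-1}_*(\mu_h|_\Sigma)$ have equal mass. By Proposition \ref{p:q}(b) and Kantorovich--Rubinstein duality, they have a coupling $(\rho_0,\tilde\rho)$ with
\[ \mathbb E_h\min\big(\mathbf d(\rho_0,\tilde\rho),\sqrt h/\varepsilon_h\big)\le C\sqrt h .\]
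Put $\rho_1=F\tilde\rho$ and form the stationary Markov chain. Write $l=\mathbf d(\rho_0,\tilde\rho)$. Put $e_0=\infty$ if $l\ge\sqrt h/\varepsilon_h$, or if $\rho_0$ or $\rho_1$ lies in $\mathcal A_h$. Otherwise $l\le h^{9/20}$, and we let $e_0$ be a large multiple of $l$.

If $D(\rho_0)\le Cl$, then \eqref{eq:comp} gives (1). If not, $\rho_0$ and $\tilde\rho$ are joined by a short path in one branch. In the free case take $\rho'=\rho_0$. In the reflecting case $\sin\theta$ is nearly constant on the path. Let $\rho'$ have the $\varphi_-$ of $\rho_0$ and the $\varphi_+$ of $\tilde\rho$, and use \eqref{eq:twist}.
\end{proof}

After decreasing the constant $c$ in $\lambda$, this and \eqref{eq:exp} give
\begin{equation}\label{eq:step}
d_{n-1}(\rho_{j+1})\ge\lambda(\rho_{j+1})\big(d_n(\rho_j)-2e_j\big),\qquad d=r\text{ or }v .
\end{equation}
Let $N_j$ be the number of $\rho_1,\dots,\rho_j$ which lie in $\Sigma_*$, and put
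\[ \EE=4h^{-1/2}\sum_{j\ge0,\ \lambda_0^{N_j}\le1/h}\lambda_0^{-N_j}e_j .\]

\begin{prop}\label{p:count}
For $A\ge1$ we have $\mathbb P_h(\rho_0\in\Sigma_*,\ \EE>A)\le C/A+o(1)$. Moreover
\[ \mathbb E_h\Big(\#\{n\ge0: A\le d_n(\rho_0)/\sqrt h\le A\lambda(\rho_0)\};\ \rho_0\in\Sigma_*,\ \EE\le A\Big)\]
is at most $C$ for $d=r$, and at most $C\mu_h(\VV)$ for $d=v$, uniformly in $A$ and $h$.
\end{prop}

\begin{proof}
Given $j$ and $N$, at most one visit $i\le j$ to $\Sigma_*$ is followed by exactly $N$ visits in $(i,j]$. By stationarity, for $g\ge0$,
\[ \mathbb E_h\Big(\sum_{j\ge0,\,N_j=N}g(e_j);\ \rho_0\in\Sigma_*\Big)\le\mathbb E_h\,g(e_0).\]
Since $\varepsilon_h\log(1/h)\to0$, the first claim follows.

If $\EE\le A\le d_n(\rho_0)/\sqrt h$, iterating \eqref{eq:step} gives
\begin{equation}\label{eq:track}
d_{n-j}(\rho_j)\ge\tfrac12\lambda(\rho_1)\cdots\lambda(\rho_j)\,d_n(\rho_0),\qquad 0\le j\le n .
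\end{equation}
The truncation in $\EE$ is never reached, because the left side is bounded. By stationarity we may count the $n$ for which the conditions hold at time $-n$ instead of time $0$. For $d=v$, if there is such an $n$, then \eqref{eq:track} gives $\rho_0\in\VV$. If $n>n'$ are both counted, then \eqref{eq:track} gives $\prod_{-n<j<-n'}\lambda(\rho_j)\le2$. So there are boundedly many visits to $\Sigma_*$ between them, and the count is bounded.
\end{proof}

\section{Dispersing billiards}

\begin{thm}\label{t:1}
Let $u$ satisfy \eqref{eq:qm}, and let $\mu$ be its semiclassical measure. Then $\mu\ne0$, and either $\supp\mu=S^*S^\circ$ or $\supp\mu$ is a union of geodesics running along closed corridors.
\end{thm}

We pass to the limit with Loeb's construction \cite{Lo}. A sample point is now a choice of one path $(\rho_j,e_j)$ for each $h$. There is a countably additive measure $\mathbf P$ which gives the event ``the path lies in $A_h$ for small $h$'' the mass $\lim\mathbb P_h(A_h)$. It is finite and shift-invariant, so Poincar\'e recurrence applies. Fatou's inequality $\mathbf E\lim X_h\le\lim\mathbb E_hX_h$ holds for $X_h\ge0$. In particular, almost surely $e_j=O(\sqrt h)$ for every $j$, and $\EE=O(1)$ if $\rho_0\in\Sigma_*$.

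Let $\mathcal H\subset\mathcal S'(\R)$ be the Hilbert space with $\|w\|_{\mathcal H}^2=\int|\langle w,g_\zeta\rangle|^2\langle\zeta\rangle^{-3}d\zeta$. By the definition of $\mu_h$,
\[ \mathbb E_h\big(\|U_{\rho_0}w\|^2_{\mathcal H}\big/|\langle U_{\rho_0}f,g_0\rangle|^2\big)\le C\|w\|_{L^2}^2 .\]
So almost surely $U_{\rho_0}f/\langle U_{\rho_0}f,g_0\rangle$ has a weak limit $\ff\in\mathcal H$. It is non-zero, since $\langle\ff,g_0\rangle=1$. For $a\in S_{1/2}$ put $\mathbf a=\lim a(\rho_0+\sqrt h\,\cdot)$. Taking $w=a^wf$ gives
\begin{equation}\label{eq:loc}
\mathbf E\,\|\mathbf a^w\ff\|_{\mathcal H}^2\le C\lim\|a^wf\|^2 .
\end{equation}

The step from $\rho_j$ to $\rho_{j+1}$ is a \emph{contact} if $r_1(\rho_j)=O(\sqrt h)$. It is \emph{grazing} if it is reflecting with $\sqrt h\ll\sin^2\theta\ll1$, and \emph{regular} in the remaining cases. By \eqref{eq:comp} and Proposition \ref{p:chain}, almost surely the same type is obtained by looking backwards from $\rho_{j+1}$. At a regular step, $F$ is uniformly smooth on a ball of radius $\gg\sqrt h$ about $\rho_j$, and $F\rho_j=\rho_{j+1}+O(\sqrt h)$.

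\begin{prop}\label{p:graz}
Almost surely no step is grazing.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the event that step $0$ is grazing. On $\mathcal G$ put $\sigma=\sqrt h/\sin\theta$, so that $\sigma\asymp\lambda(\rho_1)\sqrt h\gg\sqrt h$. By Proposition \ref{p:count} with $A$ large, almost surely the ratios $r_{n(h)}(\rho_1)/\sigma$ have only finitely many possible limits in $(0,1]$. By its time reversal, the ratios $r_{-n(h)}(\rho_0)/\sqrt h$ have only finitely many in $(A,\infty)$. Given $\delta>0$, we can therefore fix $K$ so that on $\mathcal G$, outside a set of measure $\delta$,
\[ \rho_1\in X(\epsilon\sigma,\sigma/K)\ \text{ for all }\epsilon>0,\qquad \rho_0\in Y:=X^-(K\sqrt h,R\sqrt h)\ \text{ for all }R .\]

Choose $M_h\to\infty$ so slowly that $M_h\sqrt h\le\sin^2\theta\le1/M_h$ almost surely on $\mathcal G$, at both ends of the step. Let $\chi$ be a cutoff to this range, smooth in $\log\sin\theta$, and cut off at scale $h^{1/10}$ in $(\varphi_-,\varphi_+)$ to avoid tangencies with the discs. Let $\tilde\chi$ be a similar cutoff equal to $1$ on $\supp\chi$. Both are slowly varying.

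Take a dyadic partition of unity $\psi_i$, supported where $\sin\theta\asymp2^{-i}$, and put $\sigma_i=2^i\sqrt h$. Let $\beta_i$ be a cutoff, smooth at scale $\epsilon\sigma_i$, which equals $1$ on $X(\epsilon\sigma_i,c\sigma_i/K)$ and is supported within $\epsilon\sigma_i$ of that set. Define
\[ b=\chi\sum_i\psi_i\cdot(\beta_i\circ F).\]
This satisfies \eqref{eq:class}, and $b_+$ is slowly varying. By Proposition \ref{p:q}(a),
\begin{equation}\label{eq:low}
\lim\langle b^wf,f\rangle=\lim\int b_+\,d\mu_h\ge\mathbf P(\mathcal G)-\delta .
\end{equation}

In the coordinates $(Z,\varphi)$, the symbol $b$ varies at scale $\epsilon\sqrt h$ in $Z$ and at a scale $\gg\sqrt h$ in $\varphi$. A symplectic rescaling gives $\lim\|b^w\|\le C$, independently of $\epsilon$. Put $B=\Op^+(1_Y)$. Then $\lim\|\tilde\chi^w(1-B)f\|^2\le\lim\mu_h(\supp\tilde\chi\setminus Y)\le\delta$, and so
\begin{equation}\label{eq:up}
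\lim\langle b^wf,f\rangle\le C\lim\|Bb^wB\|+C\sqrt\delta .
\end{equation}

We estimate $Bb^wB$ by Schur's test in the coherent state representation. Around any sequence of points, the blow-up of $b$ at scale $\sqrt h$ converges to a function $\mathbf b(dZ(\zeta))$ with $0\le\mathbf b\le1$. A segment $\varphi=\mathrm{const}$ of length $\sqrt h$ near $\supp b$ is mapped by $F$ to an increasing curve of length $\asymp\sigma$, on which $|dp|\asymp|d\varphi|$. By Proposition \ref{p:sparse}, the integral of $\mathbf b$ over any unit interval is at most $CK\epsilon$. Thus the limiting matrix element between $g_\zeta$ and $g_0$ is bounded by
\[ \min\big(CK\epsilon\,e^{-c|dZ(\zeta)|^2},\ C_\epsilon\langle\zeta\rangle^{-3}\big),\]
and the second bound holds uniformly in $h$. In $|\zeta|\le R/8$, the blow-up of $Y$ lies within distance $K$ of boundedly many increasing curves. These are uniformly transversal to $dZ=0$. Integrating over $Y$ gives $\lim\|Bb^wB\|\le CK^2\epsilon+C_\epsilon/R$. Let $R\to\infty$, then $\epsilon\to0$, then $\delta\to0$. By \eqref{eq:low} and \eqref{eq:up}, $\mathbf P(\mathcal G)=0$.
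\end{proof}

\begin{prop}\label{p:cont}
Almost surely every step is regular.
\end{prop}

\begin{proof}
Suppose that step $0$ is a contact. By recurrence there is almost surely a last earlier contact, at step $j<0$, and the steps in between are regular. So $\rho_0$ lies within $O(\sqrt h)$ of two smooth curves. One is the decreasing curve $Z=0$. The other is the increasing curve $Z'=0$ of trajectories coming from the earlier tangency. Hence $\rho_0=q+O(\sqrt h)$, where $q=\lim\rho_0$ is a transversal intersection of two such curves. There are countably many such points $q$. Using the next contact, we see in the same way that $\rho_1$ is within $O(\sqrt h)$ of its own limit.

Fix a point $q$ which occurs with positive measure. For $\psi\in C_c^\infty((-\infty,0))$, a cutoff $\chi$ equal to $1$ near $0$, and small $\epsilon$, put
\[ b=\psi(Z/\sqrt h)\,\chi\big((\varphi-\varphi(q))/\epsilon h^{1/4}\big).\]
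This satisfies \eqref{eq:class} with $\sin\theta\asymp h^{1/4}$. On $\supp b_+$ we have $r_{-1}=O(\sqrt h)$ and $|\varphi-\varphi(q)|\asymp h^{1/4}$. So a sequence within $O(\sqrt h)$ of $\supp b_+$ ends a contact but is not within $O(\sqrt h)$ of its limit. We have just seen that such sequences have measure zero. Hence $\|b_+^wf\|\to0$, and $\|b^wf\|\to0$ by Proposition \ref{p:q}(a). By \eqref{eq:loc}, almost surely on the event considered, $\ff$ has a half-line as a $dZ$-gap.

The time-reversed argument gives a similar negligible symbol at $\rho_{j+1}$. Multiply it by a slowly varying cutoff to the set where the intervening steps are regular, and carry it to $\rho_0$ by Proposition \ref{p:q}(a). Then $\ff$ also has a half-line as a $dZ'$-gap. Proposition \ref{p:beur} gives $\ff=0$, which is impossible.
\end{proof}

Consequently, almost surely $r_m(\rho_j)\gg\sqrt h$ for all fixed $m,j\in\mathbb Z$.

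Assume from now on that $\supp\mu\ne S^*S^\circ$. Every maximal segment in $S^\circ$ crosses a disc, so by \eqref{eq:flux} we can choose the rectangle $\VV$ with $\mu_h(\VV)\to0$.

Consider the event $\rho_0\in\Sigma_*$. On it, almost surely $\Sigma_*$ is visited infinitely often in both directions of time. Up to sign, the rows of $\lim dF^m(\rho_j)$ span nested positive cones, whose angles tend to $0$ because the determinant is $1$. They determine a linear form $\ell_j$ with positive coefficients and $\ell_j(1,1)=1$. We have
\begin{equation}\label{eq:ell}
\ell_{j+1}\circ\lim dF(\rho_j)=\pm J_j\ell_j,\qquad J_j\ge1,\qquad J_j\ge\lambda_0\ \text{ if }\rho_{j+1}\in\Sigma_* .
\end{equation}
Call an open interval $I$ \emph{forbidden at time $j$} if there is $n=n(h)$ with $r_n(\rho_j)=O(\sqrt h)$ such that one of the following holds:
\begin{enumerate}
\item for each compact $K\subset\{\ell_j\in I\}$, $\rho_j+\sqrt hK\subset\VV_n$ for small $h$;
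\item for each such $K$ and each $m$, $\rho_j+\sqrt hK\subset\RR_{n+m}$ for small $h$.
\end{enumerate}
Necessarily $n\to\infty$. The blow-up of $F$ from $\rho_j$ to $\rho_{j+1}$ is affine, and it takes forbidden intervals to forbidden intervals.

\begin{prop}\label{p:gap}
Almost surely on $\{\rho_0\in\Sigma_*\}$, every interval forbidden at time $0$ is an $\ell_0$-gap of $\ff$.
\end{prop}

\begin{proof}
Choose $\Gamma_h\to\infty$ with $\mu_h(\VV)\log\Gamma_h\to0$. Let $\mathcal N_A$ be the set of $\rho\in\Sigma_*$ such that
\[ A\le v_n(\rho)/\sqrt h\le\Gamma_h\ \text{ for some }n,\qquad\text{or}\qquad\sum_{n:\,r_n(\rho)\ge A\sqrt h}\frac{\sqrt h}{r_n(\rho)}\ge1 .\]
Proposition \ref{p:count}, applied with $A\lambda_0^i$ for $i\ge0$, gives $\lim\mu_h(\mathcal N_A)\le C/A$.

Let $G$ be the first return map of $F$ to $\Sigma_*$. Fix $k$, put $A=\lambda_0^{k/2}$, and let $b$ be the Weyl symbol of $\Op^+(1_{\mathcal N_A})$. Then $\lim\|b^wf\|^2\le C/A$. For $T\in\mathbb N$, consider the points of $\Sigma_*$ whose $k$-th return takes at most $T$ steps, with $\sin\theta\ge1/T$ at each reflection, and with $r_T,r_{-1}\ge M_h\sqrt h$. Here $M_h\to\infty$ so slowly that the last condition holds almost surely. Let $\chi$ be a cutoff to this set at scale $(M_hh)^{1/2}$, and put $a=\chi\cdot(b\circ G^k)$.

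The pieces of $a$ with different itineraries have supports at distance $\gg\sqrt h$ from each other. So do their images, since $G^k$ is injective. Applying Proposition \ref{p:q}(a) at each step gives $\lim\|a^wf\|\le\lim\|b^wf\|$. Now use \eqref{eq:loc} and let $T\to\infty$. With $\mathbf a_k=\lim b\circ G^k(\rho_0+\sqrt h\,\cdot)$, we obtain
\[ \mathbf E\big(\|\mathbf a_k^w\ff\|_{\mathcal H}^2;\ \rho_0\in\Sigma_*\big)\le C\lambda_0^{-k/2}.\]
Hence almost surely $\mathbf a_k^w\ff\to0$ as $k\to\infty$.

Put $M_k=\lim dG^k(\rho_0)$. By metaplectic covariance,
\[ \mathbf a_k^w=\frac1{2\pi}\int\beta_k(\zeta)\langle\,\cdot\,,g_{k,\zeta}\rangle g_{k,\zeta}\,d\zeta .\]
Here $g_{k,\zeta}$ are the coherent states squeezed by $M_k^{-1}$, and $0\le\beta_k\le1$ is the weak limit of the blow-up of $1_{\mathcal N_A}\circ G^k$.

Let $I$ be forbidden and $I'\Subset I$. On compact parts of the strip $\{\ell_0\in I'\}$, the distance $v_n$, or each $r_{n+m}$, lies between $c\sqrt h$ and $O(\sqrt h)$. The constant $c$ depends only on $I$ and $I'$. After applying $G^k$, these distances lie between $c\lambda_0^k\sqrt h$ and $O(\sqrt h)$, by \eqref{eq:exp}, with bounds independent of $m$. So for large $k$ the image lies in $\mathcal N_A$, and $\beta_k=1$ on the whole strip.

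The last step of $G^k$ is reflecting, so both rows of $M_k$ have size $\asymp\|M_k\|$. As $\ell_0$ lies in the cone they span, $|\ell_0\circ M_k^{-1}|\le C/\|M_k\|$. Pass to the representation in which $\ell_0^w=x$. There $g_{k,\zeta}$ is a Gaussian of width $O(\|M_k\|^{-1})$ centred at $\ell_0(\zeta)$. Its Schwartz seminorms are polynomially bounded in $\|M_k\|\langle\zeta\rangle$. For $\psi\in C_c^\infty(I')$ and $\ell_0(\zeta)\notin I'$, it follows that $\langle\psi,g_{k,\zeta}\rangle=O((\|M_k\|\langle\zeta\rangle)^{-\infty})$. Since $\|M_k\|\to\infty$, we get $\mathbf a_k^w\psi\to\psi$ in $\mathcal S$. Hence $\langle\ff,\psi\rangle=\lim_k\langle\mathbf a_k^w\ff,\psi\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
If $\mu=0$, then $u$ and $h\nabla u$ tend to $0$ in $L^2_{\rm loc}(S^\circ)$. For a cutoff $\chi$ equal to $1$ near one obstacle, $P(\chi u)=o(h)$. Proposition \ref{p:old}(b) gives $\chi u\to0$, which contradicts $\|u\|=1$.

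Now assume that $\supp\mu\ne S^*S^\circ$. We show that $\mathbf P(\rho_0\in\Sigma_*)=0$. On that event, let $I$ be the interval given by Proposition \ref{p:hole} at a point $\rho_j\in\Sigma_*$. Its interior is forbidden at time $j$. Indeed, let $K\subset\{\ell_j\in\operatorname{int}I\}$ be compact. For a large fixed $i$, the normalized rows of $dF^i$ are close to $\ell_j$. So $F^i(\rho_j+\sqrt hK)$ lies in the rectangle spanned by $F^iW$, and Proposition \ref{p:rect} applies.

Let $L$ be the least integer such that $I$ can be taken of the form $[i/L,(i+1)/L]$. It is measurable, being defined by countably many conditions. By recurrence, almost surely there are infinitely many $j<0$ with $\rho_j\in\Sigma_*$ at which $L$ and $\lim\EE$ are bounded by one number $C_0$. Carry the forbidden interval from such a time $j$ to time $0$, and put $J=J_j\cdots J_{-1}$. Its length becomes at least $J/C_0$. By Proposition \ref{p:chain}(2), step $i$ translates it by at most $2J_i\lim e_i/\sqrt h$. So by \eqref{eq:ell} it ends within $J(1+C_0)$ of the origin. As $j\to-\infty$ we have $J\to\infty$. By Proposition \ref{p:gap}, all these intervals are $\ell_0$-gaps of $\ff$.

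With time reversed, the same arguments give a gap for the form defined by the past. Its coefficients have opposite signs, so it is independent of $\ell_0$. Proposition \ref{p:beur} gives $\ff=0$. Hence $\mathbf P(\rho_0\in\Sigma_*)=0$.

Almost surely, then, all steps are free and regular, and the points $\lim\rho_j$ follow a straight line avoiding $\mathcal O$. This line is a closed geodesic. It cannot touch obstacles on both sides: by periodicity it would touch them on the left, right and left in turn, and no nearby line, such as that of $\rho_0$, could miss all three. So it runs along a closed corridor.

By \eqref{eq:flux}, almost surely every $\lim\rho_j$ lies in $\supp\mu$. Each maximal segment of the line in $S^\circ$ contains one of these points, so all these segments lie in $\supp\mu$. Again by \eqref{eq:flux}, the lines so obtained are dense in $\supp\mu$. Taking the closure completes the proof.
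\end{proof}

\section{Applications}

We combine Theorem \ref{t:1} with the argument which Burq and Zworski \cite{BZ} used in the corridors.

\begin{thm}\label{t:2}
Let $V\subset S$ be open and non-empty, and let $u$ lie in the domain of $\Delta$.

(a) If $V$ meets both edges of every corridor, there is $C=C(V)$ such that
\begin{equation}\label{eq:res}
\|u\|_{L^2(S)}\le C\big(\|u\|_{L^2(V)}+\|(\Delta+\lambda)u\|_{L^2(S)}\big),\qquad\lambda\in\R .
\end{equation}
In particular \eqref{eq:main} holds.

(b) If $V$ meets every geodesic running along a closed corridor, then for $0<h<h_0(V)$,
\begin{equation}\label{eq:log}
\|u\|_{L^2(S)}\le C\|u\|_{L^2(V)}+C\,\frac{\log(1/h)}h\,\|(h^2\Delta+1)u\|_{L^2(S)} .
\end{equation}
If $S$ has no corridors, both estimates hold for every non-empty open $V$.
\end{thm}

\begin{proof}
If (b) fails, there is a sequence satisfying \eqref{eq:qm} whose measure vanishes over $V$. Both alternatives of Theorem \ref{t:1} are then impossible.

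If (a) fails, there is a normalized sequence for which the right side of \eqref{eq:res} tends to $0$. Clearly $\lambda$ is bounded below. If it stays bounded, a limit is an eigenfunction vanishing on $V$, which is impossible by analyticity. So $\lambda=h^{-2}\to\infty$ and $Pu=o(h^2)$. By Theorem \ref{t:1}, $\supp\mu$ is a non-empty union of corridor geodesics which miss $V$.

Write a corridor as $\{0<y<w\}$, with a periodic coordinate $x$ along it. For small $\delta$, the geodesics $y=\mathrm{const}$ within $\delta$ of the edges meet $V$. Choose $\psi\in C_c^\infty(\R)$ equal to $1$ near $\pm1$ and vanishing at the $x$-components of all other corridor directions. Put $v=\psi(hD_x)u$. Then $v\to0$ in $L^2(\{y\in J\})$ for any $J\Subset(0,\delta)\cup(w-\delta,w)$.

Let $\chi\in C_c^\infty((0,w))$ equal $1$ near $[\delta,w-\delta]$, with $\supp\chi'\subset J$. Then
\[ (\Delta+\lambda)(\chi v)=\chi\psi(hD_x)(\Delta+\lambda)u+2\partial_y(\chi'v)-\chi''v\]
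tends to $0$ in $L^2_xH^{-1}_y$. Proposition \ref{p:old}(a), applied to each Fourier mode in $x$, gives $\chi v\to0$. So $\supp\mu$ contains no geodesic running along this corridor. This holds for every corridor, and we have a contradiction.
\end{proof}

\begin{rem}
For one circular obstacle of radius $r\in[\sqrt2/4,1/2)$ centred at $0$, the edges are $x=\pm r$ and $y=\pm r$. So \eqref{eq:main} holds when $V$ consists of two arbitrarily small discs about $\pm(r,r)$, and $V$ need not touch the obstacle. In any Sinai billiard, $V$ can be the complement of a small neighbourhood of a closed orbit with a transversal reflection. This replaces the lower bound $1/(C\log\lambda)$ in \cite[Remark 3]{BZ} by a constant.
\end{rem}

\begin{rem}
By the resolvent criteria of \cite{BZ2},\cite{Mi}, \eqref{eq:res} gives exact controllability of the Schr\"odinger equation from $V$ in some finite time. Together with \eqref{eq:log} it gives controllability in any positive time.
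\end{rem}

\begin{rem}
Every corridor carries quasimodes $\chi(y)e^{ix/h}$ with $Pu=O(h^2)$. So the second alternative in Theorem \ref{t:1} cannot be dropped, and \eqref{eq:log} holds for all non-empty open $V$ \emph{if and only if} there are no corridors. For exact eigenfunctions we do not prove that the condition on the edges is necessary. Bouncing ball eigenfunctions, which Li and Zworski \cite{LZ} constructed in stretched stadia, suggest that some condition is needed. Finally, our proof uses positive curvature in an essential way, whereas the argument of \cite{BZ} for a neighbourhood of $\partial\mathcal O$ does not use it.
\end{rem}

\end{document}
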